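# On Grothendieck's Conjecture about Principal Homogeneous Spaces for Split Groups over Singular and Ramified Rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every split reductive group $G$ we find the largest $d$ such that, over all noetherian semilocal rings of dimension at most $d$, a $G$-torsor that is trivial over each residue field is trivial. For a simply connected group which is not special, $E_8$ included, the answer is $3$. No regularity, excellence or condition on the characteristic is needed. As an application we obtain the Grothendieck–Serre conjecture for all split groups over ramified regular local rings of dimension three, and of dimension four when $2$ is invertible or the ring is $p$-adically complete.

---

Let $R$ be a regular local ring with field of fractions $K$, and let $G$ be a reductive group scheme over $R$. The conjecture of Grothendieck and Serre [Gr] predicts that a $G$-torsor over $R$ which is trivial over $K$ is trivial.

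After many special cases, among them the special unitary groups of Zainoulline [Za], it was proved for rings containing a field by Fedorov and Panin [FP], [Pa], and for all unramified rings by Liu [Li]. These proofs fibre $\operatorname{Spec}R$ into smooth curves, which is impossible when $R$ is ramified. The closest results in the ramified case are those of Guo [G2], for quasi-split groups in dimension two, and of Tursunbaev [Tu], for special orthogonal groups with $2$ invertible.

Call a torsor *pointwise trivial* if it is trivial over the residue field of every prime ideal. Over a regular ring this is the same as generic triviality, but the notion makes sense over any ring. Let $d(G)$ be the supremum of those $d$ for which every pointwise trivial $G$-torsor over every noetherian semilocal ring of dimension at most $d$ is trivial.

**Main Theorem.** *Let $G$ be a split reductive group with derived group $G'$.*

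(a) *If $G'$ is a product of groups $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$, then $d(G)=\infty$.*

(b) *If $G'$ is simply connected but not of this form, then $d(G)=3$.*

(c) *If $G'$ is not simply connected, then $d(G)=1$.*

Part (a) is classical. The lower bounds in (b) and (c) are proved in sections 1 and 2. It is essential to allow singular rings, because the induction passes from $R$ to an arbitrary hypersurface in $\operatorname{Spec}R$.

In section 3 we deduce the cases of the conjecture listed in the abstract, a version of it for singular rings, and a product formula. Section 4 gives the upper bounds. In particular, the statement already fails for $G_2$ over a factorial ordinary double point of dimension four.

We do not prove the conjecture in full. Non-split groups are not treated, and section 4 shows that from dimension four on any proof must use regularity for more than pointwise triviality.

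Two ideas come from earlier work. Approximation along a completion is the method of Nisnevich [Ni] in dimension one. Lowering the rank by means of a highest weight vector is the method of surjective stability for $K_1$ of Chevalley groups, see Stein [St].

## Agreements

Semilocal rings are commutative and noetherian. Split groups are regarded as group schemes over $\mathbb Z$, and simple roots are numbered as in Bourbaki. Our torsors are smooth and affine. Hence a trivialization lifts along any henselian ideal, in particular along a nilpotent ideal or to a completion.

For a semilocal ring $R$ and variables $t=(t_1,\dots,t_n)$, let $R(t)$ be the localization of $R[t]$ at the polynomials whose coefficients generate the unit ideal. This ring is semilocal, flat over $R$, and of the same dimension as $R$. It is regular, or local, if $R$ is.

We use the following known results for a split reductive group $G$.

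**F1** ([Ni], [G1]). A generically trivial $G$-torsor over a discrete valuation ring is trivial.

**F2** ([FP], [C1], [Li]). The same holds over a semilocal domain which is flat and geometrically regular over $\mathbb Z$ or over $\mathbb Q$.

**F3** ([C2], Theorem 4.5). Let $C$ be a smooth affine curve over a semilocal ring $R$, with a section $\sigma$. If a $G$-torsor over $C$ is trivial outside a closed subscheme finite over $R$, then its pullback along $\sigma$ is trivial.

Applying **F1** along a regular system of parameters of each localization, we see that a generically trivial torsor over a regular ring is pointwise trivial.

## 1. Reduction Theorem

Let $G$ be a split reductive group, $Y$ a smooth $\mathbb Z$-scheme with a left action of $G$, and $c\ge1$ an integer. We impose three axioms.

**E.** (embedding) $Y$ is a $G$-stable closed subscheme of $V\setminus 0$, for a representation of $G$ on a free $\mathbb Z$-module $V$ of finite rank.

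**C.** (chart) $Y$ contains an open subscheme isomorphic to $\mathbb A^a\times\mathbb G_m^b$.

**L.** (lifting) There are an open $\Omega\subset Y$ whose complement has codimension at least $c$ in every fibre over $\mathbb Z$, an open $U\subset\mathbb A^m_{\mathbb Z}$, and a morphism $\varphi:U\to\Omega$ such that $U(S)\to\Omega(S)$ is onto for every ring $S$.

For a $G$-torsor $E$ we write $Y_E=E\times^GY$.

**Theorem (Reduction).** *Let $R$ be a semilocal ring with $\dim R\le c$, and let $h$ be a nonzerodivisor in its Jacobson radical. Let $E$ be a $G$-torsor over $R$ which is trivial over $R/h$ and over $R[1/h]$. Then $Y_E$ has a point over $R(t_1,\dots,t_{a+b})$.*

In 1.1 we show that a formal point of $Y_E$ in good position can be made algebraic. In 1.2 we produce such a point.

### 1.1. Approximation Lemma

Let $R$ and $h$ be as in the theorem, with no condition on the dimension. Let $\hat R$ be the $h$-adic completion, and let $s$ be a trivialization of $E$ over $R[1/h]$. For $y\in Y_E(\hat R)$, denote by $\bar y\in Y(\hat R[1/h])$ the point that corresponds to $y$ under $s$.

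**Lemma 1.** *If $\bar y\in\Omega(\hat R[1/h])$ for some $y\in Y_E(\hat R)$, then $Y_E(R)\ne\varnothing$.*

*Proof.* Give $\hat R[1/h]$ the ring topology in which the subgroups $h^k\hat R$ form a basis of neighbourhoods of zero. The subring $R[1/h]$ is dense, and $R[1/h]\cap h^k\hat R=h^kR$.

**I.** Write $\bar y=\varphi(x)$ with $x\in U(\hat R[1/h])$. Choose polynomials $f_1,\dots,f_r$ whose nonvanishing loci have union $U$. After replacing them by powers, each $g_i=f_i\varphi$ is a polynomial map $\mathbb A^m\to V$. There are $a_i\in\hat R[1/h]$ with $\sum a_if_i(x)=1$, and then $\bar y=\sum a_ig_i(x)$.

Approximate $x$ and the $a_i$ by $x'$ and $a_i'$ with entries in $R[1/h]$. The element $u=\sum a_i'f_i(x')$ lies in $1+h^kR$, with $k$ as large as we wish. It is a unit, because $h$ lies in the radical. So $x'\in U(R[1/h])$, and
$$\varphi(x')=u^{-1}\sum a_i'g_i(x')$$
is a point of $Y(R[1/h])$ arbitrarily close to $\bar y$.

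**II.** Let $M=E\times^GV$, a finitely generated projective $R$-module. By means of $s$, regard $\varphi(x')$ as an element $y'\in M[1/h]$. If the approximation is close enough, then $y'-y\in h(M\otimes\hat R)$. Hence $y'\in M$ and $y'\equiv y\pmod h$, so $y'$ is nowhere zero on $\operatorname{Spec}R$.

By **E**, the scheme $Y_E$ is closed in $M\setminus0$. The section $y'$ lies in $Y_E$ over $R[1/h]$, and $h$ is a nonzerodivisor. Therefore $y'\in Y_E(R)$. ∎

### 1.2. The Proof of the Reduction Theorem

Put $B=\hat R[1/h]$. Since $E$ is trivial over $R/h$, it has a trivialization $s_0$ over $\hat R$. Write $s_0=s\gamma$ with $\gamma\in G(B)$.

Let $R_1=R(t_1,\dots,t_{a+b})$. The element $h$ is still a nonzerodivisor in the radical of $R_1$. Let $\hat R_1$ be the $h$-adic completion, and put $B_1=\hat R_1[1/h]$.

**I.** By **C**, the variables $t_i$ define a point $\eta\in Y(R_1)$. The corresponding morphism $\operatorname{Spec}\hat R_1\to Y_{\hat R}$ is flat. Indeed, $\hat R\otimes_RR_1$ is a localization of $\hat R[t]$, so it is noetherian and flat over $Y_{\hat R}$, and $\hat R_1$ is its $h$-adic completion.

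Since $\gamma$ acts on $Y_B$ by an automorphism, the morphism
$$\gamma\eta:\operatorname{Spec}B_1\longrightarrow Y_B$$
is flat as well.

**II.** At a point outside $\Omega_B$, the local ring of $Y_B$ has dimension at least $c$. By flatness, a prime of $B_1$ mapping to such a point has height at least $c$. But $h$ lies in all maximal ideals of $\hat R_1$, so
$$\dim B_1<\dim\hat R_1=\dim R\le c.$$
There is therefore no such prime, and $\gamma\eta\in\Omega(B_1)$.

The point $y=s_0\eta\in Y_E(\hat R_1)$ satisfies $\bar y=\gamma\eta$. Lemma 1, applied over $R_1$, finishes the proof. ∎

## 2. Rings of Dimension at Most Three

**Theorem.** *Let $R$ be a semilocal ring and $G$ a split reductive group. Assume that $\dim R\le1$, or that $\dim R\le3$ and $G'$ is simply connected. Then every pointwise trivial $G$-torsor over $R$ is trivial.*

In 2.1 we check the axioms for cones over flag varieties. Subsection 2.2 contains three lemmas on changing the ring or the group, and 2.3 contains the proof.

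### 2.1. Cones over Flag Varieties

Let $G$ be split, simple and simply connected, with a split maximal torus $T$ and opposite Borel subgroups $B^\pm\supset T$. Let $\alpha$ be a simple root, $\omega$ its fundamental weight, and $P\supset B^+$ the corresponding maximal parabolic subgroup. Put
$$P_0=\ker(\omega:P\to\mathbb G_m),\qquad Y=G/P_0.$$
The group $P_0$ is the semidirect product of the unipotent radical of $P$ with a split simply connected group $G_\alpha$. The diagram of $G_\alpha$ is obtained from that of $G$ by deleting $\alpha$.

Choose a proper subdiagram $\Gamma$ of type $A_{n-1}$ that has $\alpha$ as an end vertex. Let $c$ be the least number of vertices on a path from $\alpha$ to a vertex outside $\Gamma$.

**Lemma 2.** *The scheme $Y$ satisfies **E**, **C** and **L** with this $c$.*

*Proof.* The line bundle on $G/P$ attached to $\omega$ is very ample ([Ja], II.8.5), and $Y$ is the affine cone over $G/P$ without its vertex. This gives **E**. The part of $Y$ over the big cell gives **C**. It remains to check **L**.

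**I.** Let $H\cong\mathrm{SL}_n$ be the subgroup with diagram $\Gamma$. Let $Q\supset B^-$ be the parabolic subgroup with Levi subgroup $TH$, and let $N$ be its unipotent radical. Put $\Omega=QP/P_0$, an open subscheme of $Y$.

We have $T=\alpha^\vee(\mathbb G_m)\cdot(T\cap P_0)$ and $\alpha^\vee(\mathbb G_m)\subset H$. So $\Omega$ is the orbit of the base point under $N\rtimes H$. The stabilizer is $N_0\rtimes H_0$, where $N_0=N\cap P$ is a product of root subgroups and $H_0=H\cap P_0$ is the stabilizer of the first basis vector in $\mathrm{SL}_n$. Define $\varphi$ to be the projection
$$U=(N\rtimes H)/H_0\cong N\times(\mathbb A^n\setminus0)\longrightarrow(N\rtimes H)/(N_0\rtimes H_0)=\Omega.$$
As $N$ is an affine space, $U$ is open in an affine space.

**II.** The standard filtration of $N$ has quotients which are vector groups with a linear action of $H$ ([SGA3], XXVI, 2.1). Intersecting it with $P$, we get a filtration of $N_0$ with the same property for $H_0$.

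The fibre of $\varphi$ over an $S$-point of $\Omega$ is a torsor under a twist of $N_0$ by an $H_0$-torsor. This twist is a successive extension of vector bundles over $\operatorname{Spec}S$. Hence the fibre has a section.

**III.** Over a field, $G/P$ is the union of the cells $B^-wP/P$, where $w$ runs through the minimal coset representatives. Such a cell has codimension $\ell(w)$. If a reduced word for $w$ uses only vertices of $\Gamma$, the cell lies in $QP/P$.

Otherwise, consider the set of vertices used by $w$. Each of its connected components contains a right descent of $w$, and the only right descent is $\alpha$. So this set is connected, contains $\alpha$, and is not contained in $\Gamma$. It follows that $\ell(w)\ge c$. ∎

We will use the following choices. In each row $\alpha$ is the first vertex listed.

| $G$ | $\Gamma$ | $c$ | $G_\alpha$ |
|---|---|---|---|
| $B_n,\ n\ge3$ | $\alpha_1,\dots,\alpha_{n-1}$ | $n$ | $B_{n-1}$ |
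| $D_n,\ n\ge4$ | $\alpha_1,\dots,\alpha_{n-1}$ | $n-1$ | $D_{n-1}$ |
| $F_4$ | $\alpha_1,\alpha_2$ | $3$ | $C_3$ |
| $E_6$ | $\alpha_1,\alpha_3,\alpha_4,\alpha_5,\alpha_6$ | $4$ | $D_5$ |
| $E_7$ | $\alpha_7,\alpha_6,\alpha_5,\alpha_4,\alpha_3,\alpha_1$ | $5$ | $E_6$ |
| $E_8$ | $\alpha_8,\alpha_7,\alpha_6,\alpha_5,\alpha_4,\alpha_3,\alpha_1$ | $6$ | $E_7$ |

**Proposition.** *Let $G$, $c$ and $G_\alpha$ be as in the table, and let $R$, $h$ and $E$ be as in the Reduction Theorem. Then over some ring $R(t)$ the torsor $E$ is induced from a pointwise trivial $G_\alpha$-torsor.*

*Proof.* A point of $Y_E$ over $R(t)$ is a reduction of $E$ to $P_0$. Over an affine scheme, every $P_0$-torsor is induced from its quotient $G_\alpha$-torsor.

For a field $F$, the group $G(F)$ is transitive on $(G/P)(F)$, and $\alpha^\vee(F^*)$ is transitive on the fibre of $Y(F)$ over the base point. So $G(F)$ is transitive on $Y(F)$, and every reduction of the trivial $G$-torsor over $F$ to $P_0$ is trivial. Since $E$ is pointwise trivial, so is its reduction. ∎

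### 2.2. Changing the Ring or the Group

**Lemma 3.** *Let $G$ be split reductive and $R$ semilocal. A $G$-torsor over $R$ that is trivial over $R(t_1,\dots,t_n)$ is trivial.*

*Proof.* We may assume $n=1$. The torsor is trivial over $R[t][1/g]$ for a polynomial $g$ that is nonzero modulo every maximal ideal. The complement of this open set in $\mathbb P^1_R$ is the support of a closed subscheme $Z$ finite over $R$.

By the Chinese remainder theorem, there is a monic $w\in R[t]$ of positive degree that is coprime to $tg$ modulo every maximal ideal. The smooth affine curve $\mathbb P^1_R\setminus\{w=0\}$ contains $Z$ and the zero section. Apply **F3** to the constant torsor on this curve. ∎

**Lemma 4.** *For $G$ split reductive and $R$ semilocal, the map $H^1(R,G')\to H^1(R,G)$ is surjective and has trivial kernel.*

*Proof.* The quotient $G/G'$ is a split torus, so it has no nontrivial torsors over $R$. The projection $G\to G/G'$ has a section with values in a split maximal torus, so it is onto on $R$-points. ∎

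Torsors under $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$ over semilocal rings are trivial. Thus Lemma 4 gives part (a) of the Main Theorem.

The split octonion and Albert algebras give closed embeddings $G_2\subset\mathrm{Spin}_8$ and $F_4\subset E_6$ of split simply connected groups over $\mathbb Z$, see [GPR].

**Lemma 5.** *Let $H\subset G$ be one of these two embeddings. For every semilocal ring $R$, the map $H^1(R,H)\to H^1(R,G)$ has trivial kernel.*

*Proof.* Over a field of characteristic zero this is known: the embeddings preserve the Rost invariant, which has trivial kernel for the split groups $G_2$ and $F_4$ ([GMS], [Ga]). So the $H$-torsor $G\to G/H$ is trivial at the generic point of the smooth affine $\mathbb Z$-scheme $G/H$. By **F2**, it is trivial over every semilocal ring of $G/H$.

An element of the kernel over $R$ is the pullback of this torsor along a point $\operatorname{Spec}R\to G/H$. Such a point factors through one of these semilocal rings. ∎

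### 2.3. The Proof of the Theorem

We use induction on $\dim R$. We may assume that $R$ is reduced and connected. If $\dim R=0$, then $R$ is a field and there is nothing to prove.

Otherwise no maximal ideal is a minimal prime, so the Jacobson radical contains a nonzerodivisor. Our torsor $E$ is trivial over the total ring of fractions. Hence it is trivial over $R[1/h]$ for some nonzerodivisor $h$ in the radical. By induction it is also trivial over $R/h$.

**I.** Let $\dim R=1$. Take $Y=G$, embedded in a space of matrices through a closed embedding $G\subset\mathrm{SL}_N$. Let $U=\Omega$ be the big cell. The axioms hold with $c=1$, and $Y_E=E$. So $E$ is trivial by the Reduction Theorem and Lemma 3.

**II.** Let $\dim R\le3$, with $G'$ simply connected. Lemma 4, applied to $R$ and to its residue fields, allows us to assume $G=G'$. We may then treat the simple factors separately. By Lemma 5, type $G_2$ follows from type $D_4$.

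For the other types we use a second induction, on the rank, for all rings of the given dimension at once. Types $A$ and $C$, which include $B_2$ and $D_3$, are covered by part (a) of the Main Theorem. Every remaining type occurs in the table with $c\ge3$.

By the Proposition, $E$ is induced over some $R(t)$ from a pointwise trivial $G_\alpha$-torsor. This torsor is trivial, since $\dim R(t)=\dim R$ and $G_\alpha$ has smaller rank and is not of type $G_2$. By Lemma 3, $E$ is trivial. ∎

## 3. Applications

### 3.1. Regular Rings

**Theorem.** *Let $R$ be a regular semilocal domain, possibly ramified, with field of fractions $K$. Let $G$ be any split reductive group. The kernel of*
$$H^1(R,G)\longrightarrow H^1(K,G)$$
*is trivial in each of the following cases:*

(a) *$R$ is henselian along an ideal $I$ with $\dim R/I\le3$;*

(b) *$R$ is local of dimension four and $2\in R^*$.*

Case (a) includes all $R$ of dimension at most three, with $I=0$. It also includes all $p$-adically complete $R$ of mixed characteristic and dimension four, for every prime $p$.

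*Proof.* **I.** Choose a central extension $1\to\mathbb G_m^r\to\tilde G\to G\to1$ in which $\tilde G$ is split with simply connected derived group. Let $E$ be a generically trivial $G$-torsor.

The obstruction to lifting $E$ to $\tilde G$ lies in $H^2(R,\mathbb G_m)^r$. It vanishes, because $H^2(R,\mathbb G_m)$ embeds in $H^2(K,\mathbb G_m)$ for regular $R$. Any lift is generically trivial by Hilbert's Theorem 90. So, by Lemma 4, we may assume that $G$ is simple and simply connected. By **F1**, $E$ is pointwise trivial.

In case (a), $E$ is trivial over $R/I$ by section 2, and hence over $R$. We turn to case (b), where types $A$ and $C$ need no argument.

**II.** Let $G$ be of type $B$ or $D$. The quadratic space attached to $E$ becomes isometric to the split one over $K$. By Balmer and Walter [BW], the map of Witt groups $W(R)\to W(K)$ is injective for a regular local ring of dimension at most four with $2$ invertible. By Witt cancellation, the space is isometric to the split one over $R$.

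Correcting the isometry by a reflection if necessary, we see that the induced $\mathrm{SO}$-torsor is trivial. Thus $E$ comes from the central subgroup $\mu_2$. This subgroup lies in a split torus of $G$, so $E$ is trivial.

**III.** Let $G$ be of type $E_6$, $E_7$ or $E_8$, taken in this order. Choose a nonzero $h$ in the maximal ideal such that $E$ is trivial over $R[1/h]$. The ring $R/h$ may be very singular, but it has dimension three. So $E$ is trivial over it by section 2.

Here $c\ge4$, and the Proposition of 2.1 applies. Over a four-dimensional regular local ring $R(t)$, the torsor $E$ is induced from a generically trivial torsor of type $D_5$, $E_6$ or $E_7$, respectively. That torsor is trivial by the case treated just before. Lemma 3 shows that $E$ is trivial.

Finally, types $G_2$ and $F_4$ follow from types $D_4$ and $E_6$ by Lemma 5. ∎

### 3.2. Singular Rings

In this subsection $G$ is split and $G'$ is simply connected.

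**Corollary 1.** *On a noetherian scheme of dimension at most three, every Nisnevich-locally trivial $G$-torsor is Zariski-locally trivial.*

*Proof.* Such a torsor is pointwise trivial. Apply section 2 to the local rings. ∎

**Corollary 2.** *Let $R$ be a semilocal domain of dimension at most three. Assume that every point of $\operatorname{Spec}R$ is the image of a regular point, with the same residue field, of some birational $R$-scheme of finite type. Then every generically trivial $G$-torsor over $R$ is trivial.*

*Proof.* By **F1**, the torsor is pointwise trivial. ∎

For example, toric resolution shows that the hypothesis holds for the local rings of three-dimensional split toric varieties.

**Corollary 3 (Product formula).** *Let $R$ be a semilocal ring of dimension at most three, let $h\in R$, and let $\hat R$ be the $h$-adic completion. Then*
$$G(\hat R[1/h])=G(R[1/h])\cdot G(\hat R).$$

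*Proof.* By formal gluing, an element $\gamma$ of the left side defines a torsor over $R$ that is trivial over $\hat R$ and over $R[1/h]$. This torsor is pointwise trivial, hence trivial. A trivialization gives the required factorization of $\gamma$. ∎

For unramified regular rings this formula is deduced from the conjecture in [C1] and [Li].

## 4. Sharpness of the Bounds

Both examples below use the fact that an open subset of an affine space has no Chow groups in positive codimension.

### 4.1. Dimension Four

Let $\mathbb H$ be the algebra of real quaternions, and let $q$ be its norm form, the sum of four squares. Let $R$ be the local ring at the origin of the hypersurface
$$X:\quad q(y)=w^2(1+w),\qquad (w,y)\in\mathbb A^1_{\mathbb R}\times\mathbb A^4_{\mathbb R}.$$
This is an ordinary double point of dimension four. It is factorial by [SGA2], XI, 3.14. Let $\mathbb O$ be the octonion algebra over $R$ obtained by doubling $\mathbb H$ with parameter $1+w$. Its norm form is $q\perp-(1+w)q$.

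**Theorem.** *The algebra $\mathbb O$ splits over every residue field of $R$, but does not split over $R$. The corresponding $G_2$-torsor stays nontrivial in each split simply connected group of type $B_n$ $(n\ge3)$, $D_n$ $(n\ge4)$, $F_4$, $E_6$, $E_7$ or $E_8$.*

*Proof.* **I.** At a point with $w\ne0$ we have $1+w=q(y/w)$. At a point with $w=0$ we have $1+w=1$. In both cases the norm form is isotropic, so $\mathbb O$ splits.

**II.** Suppose that $\mathbb O$ splits over $R$. Witt cancellation gives $(1+w)q\cong q$, so $1+w=q(\xi)$ for some $\xi\in\mathbb H\otimes R$. Consider the morphism
$$f:\mathbb A^4\to X,\qquad z\mapsto\bigl(q(z)-1,\ (q(z)-1)z\bigr).$$
It contracts the affine quadric $\Sigma=\{q(z)=1\}$ to the origin. So $\zeta=\xi\circ f$ is defined on a Zariski neighbourhood $W$ of $\Sigma$. It satisfies $q(\zeta(z))=q(z)$, and on $\Sigma$ it equals a constant $\zeta_0$ of norm $1$.

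Shrink $W$ so that $q$ is invertible on it. Then
$$\rho(z)=z\,\zeta(z)^{-1}\zeta_0$$
is a retraction $W\to\Sigma$. Hence the identity of $\mathrm{CH}^3(\Sigma)$ factors through $\mathrm{CH}^3(W)=0$.

On the other hand, the projective closure of $\Sigma$ has no real points at infinity. So the degree modulo $2$ is well defined on $\mathrm{CH}^3(\Sigma)=\mathrm{CH}_0(\Sigma)$, and it is nonzero on a real point. This contradiction shows that $\mathbb O$ does not split.

**III.** Let $G$ be one of the listed groups. The standard inclusions $G_2\subset\mathrm{Spin}_7\subset G$ preserve the Rost invariant [GMS].

Let $A$ be the completion of the local ring of $\mathbb A^5_{\mathbb R}$ at the origin along the equation of $X$. This is a regular local ring, and $\mathbb O$ is defined over $A$ by the same formula. Suppose that the induced $G$-torsor is trivial over $R$. Then it is trivial over $A$. So the Rost invariant of $\mathbb O$ vanishes over the field of fractions of $A$, and $\mathbb O$ splits over that field. By **F2** it splits over $A$, and hence over $R$. This contradicts step II. ∎

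Together with Lemma 4 and section 2, this proves part (b) of the Main Theorem.

### 4.2. Dimension Two

For the Brauer group, examples of this kind on singular surfaces are classical, see [Oj]. The following construction works for all the groups in question.

**Theorem.** *If $G'$ is not simply connected, then some two-dimensional noetherian local domain carries a nontrivial pointwise trivial $G$-torsor.*

*Proof.* We work over $\mathbb C$.

**I.** Let $\mu$ be the kernel of the simply connected cover $G^{\rm sc}\to G'$. Choose $z\in\mu$ and a character $\chi$ of $\mu$ with $\chi(z)\ne1$. The group $G^{\rm sc}(\mathbb C)$ is generated by root subgroups. So there is a morphism $\mathbb A^1\to G^{\rm sc}$ that sends $0$ to $1$ and $1$ to $z$.

Let $\Sigma=\{f=0\}\subset\mathbb A^2$ be the nodal cubic obtained from $\mathbb A^1$ by identifying $0$ and $1$. Our morphism descends to $\gamma:\Sigma\to G'$. The character $\chi$ defines a line bundle on $G'$. Its pullback to $\Sigma$ is the trivial bundle on $\mathbb A^1$ glued by $\chi(z)^{\pm1}$, and this is nontrivial.

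Open subsets of $\mathbb A^2$ have trivial Picard group, and the variety $G$ retracts onto $G'$. Therefore $\gamma$ does not extend to a morphism from a neighbourhood of $\Sigma$ to $G$.

**II.** Put $\mathfrak n=f\,\mathbb C[x,y]$ and
$$\Lambda=\mathbb C+\mathfrak n=\mathbb C[x,y]\times_{\mathbb C[\Sigma]}\mathbb C.$$
Torsors satisfy Milnor patching for such a fibre product ([Li], section 3). So $\gamma$ glues the trivial torsors over $\mathbb C[x,y]$ and $\mathbb C$ to a $G$-torsor $E$ over $\Lambda$. A trivialization over $\Lambda_{\mathfrak n}$ would extend $\gamma$ to a neighbourhood of $\Sigma$, so there is none.

The torsor $E$ is trivial over $\Lambda[1/f]=\mathbb C[x,y][1/f]$. It is also trivial over $\Lambda/f\Lambda$, because $\mathfrak n^2\subset f\Lambda$.

**III.** The ring $\Lambda$ is the filtered union of its finitely generated subalgebras $\Lambda_i$ that contain $f$, $fx$ and $fy$. All of them are two-dimensional domains. For large $i$, the torsor $E$ comes from a torsor over $\Lambda_i$ that is trivial over $\Lambda_i[1/f]$ and over $\Lambda_i/f\Lambda_i$. This torsor is pointwise trivial. It is nontrivial over the local ring of $\Lambda_i$ at $\mathfrak n\cap\Lambda_i$, because it is nontrivial over $\Lambda_{\mathfrak n}$. ∎

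This proves part (c) and completes the proof of the Main Theorem.
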